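# The limit law of the secular coefficients of a random unitary matrix

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the limiting distribution of the $n$-th coefficient of the characteristic polynomial of a Haar unitary matrix of size $N$, in the whole range $n\to\infty$, $n\le N/2$. This includes the middle coefficient, which Diaconis and Gamburd asked about. The result extends to the circular $\beta$-ensemble for every $\beta\ge2$. We also prove, for every $\beta>0$, that the critical power of the characteristic polynomial converges to critical Gaussian multiplicative chaos.

## 1. Introduction

The circular $\beta$-ensemble (C$\beta$E) consists of $N$ points $e^{\mathrm i\theta_j}$ on the unit circle $\mathbb T$, with density proportional to $\prod_{j<k}|e^{\mathrm i\theta_j}-e^{\mathrm i\theta_k}|^\beta$. For $\beta=2$ these are the eigenvalues of a Haar unitary matrix. The *secular coefficients* are defined by
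$$\chi_N(z)=\prod_{j=1}^N(1-ze^{-\mathrm i\theta_j})=\sum_{n=0}^Nc_n^{(N)}z^n .$$
Since $c^{(N)}_{N-n}=c_N^{(N)}\overline{c_n^{(N)}}$, we take $n\le N/2$. Put $\vartheta=2/\beta$. Haake et al. [HKSSZ] found that
$$\sigma_{N,n}^2:=\mathbb E|c_n^{(N)}|^2=\binom Nn\frac{(\vartheta)_n(\vartheta)_{N-n}}{(\vartheta)_N},$$
where $(x)_n$ is the rising factorial. For $\beta=2$ this equals $1$.

### 1.1 Previous results

Diaconis and Gamburd [DG] found the limit law for $\beta=2$ and fixed $n$. They asked what happens when $n$ grows with $N$, in particular for the middle coefficient. Najnudel, Paquette and Simm [NPS] determined the order of magnitude for all $n\le N/2$ and $\beta\ge2$. For $\beta=2$ it is $(\log n)^{-1/4}$, so the middle coefficient tends to zero.

Limit laws at the correct scale are known only for sublinear $n$:

- $\beta>4$ and $n=o(N)$ [NPS];
- $\beta>2$ and $n=o(N)$ (Najnudel, Paquette, Simm and Vu [NPSV]);
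- $\beta=2$ and $n\sqrt{\log n}\,\log\log n=o(N)$ (Atherfold and Najnudel [AN]).

These results come from comparison with the case $N=\infty$, the holomorphic multiplicative chaos. That model is an analogue of random multiplicative functions [H, GW]. Its low moments were studied by Soundararajan and Zaman [SZ] and, for non-Gaussian inputs, by Gu and Zhang [GZ]. The comparison breaks down when $n\asymp N$, and [NPS] raised the possibility of a different limit there. To our knowledge, no limit law at the correct scale was known in that range for any $\beta$.

### 1.2 The unitary group

**Theorem 1.** *Let $\beta=2$.*

*(a) If $n\to\infty$ and $N-2n\to\infty$, then $(\pi\log n)^{1/4}c_n^{(N)}$ converges in law to the distribution on $\mathbb C$ with density $\pi^{-1}(1+|w|^2)^{-2}$. Moreover, for $0<q<1$,*
$$\mathbb E|c_n^{(N)}|^{2q}\sim\frac{\pi q}{\sin \pi q}\,(\pi\log n)^{-q/2}.$$

*(b) If $N=2n\to\infty$, then $(\pi\log n)^{1/4}c_n^{(N)}$ converges in law to $e^{\mathrm i\phi}S$. Here $\phi$ is a uniform angle, and $S$ is an independent Student variable with density $(2+x^2)^{-3/2}$ on $\mathbb R$. Absolute moments of order in $(0,2)$ converge. In particular, $\mathbb E|c_{N/2}^{(N)}|\sim\sqrt2\,(\pi\log N)^{-1/4}$.*

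The remaining cases, in which $N-2n$ is a positive constant, are part of Theorem 2.

### 1.3 Setting and quoted results

Let $\alpha_1,\alpha_2,\dots$ be independent and rotation invariant, with $\mathbb P(|\alpha_j|^2>x)=(1-x)^{j/\vartheta}$ on $[0,1]$. Thus
$$v_j:=\mathbb E|\alpha_j|^2=\frac{\vartheta}{j+\vartheta},\qquad \mathbb E|\alpha_j|^p\le C_pj^{-p/2}.$$
Let $\eta$ be uniform on $\mathbb T$ and independent of the $\alpha_j$. Put $P_0=1$ and $P_j^*(z)=z^j\overline{P_j(1/\bar z)}$, and define $P_j$ by the Szegő recursion
$$P_j=P_{j-1}-\alpha_jzP_{j-1}^*,\qquad P_j^*=zP_{j-1}^*-\bar\alpha_jP_{j-1}.\tag{1}$$
Besides classical inequalities and central limit theorems, we use two groups of known results.

**(A) The coupling** ([KN]; [CN, Proposition 3.1]; see also [LN, §1]). The polynomial $\chi_N=P_{N-1}-\eta zP_{N-1}^*$ has the law of the C$\beta$E characteristic polynomial. Almost surely, locally uniformly in the open unit disc,
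$$P_j\to P_\infty=e^{\sqrt\vartheta G},\qquad G(z)=\sum_{k\ge1}\mathcal N_kz^k/\sqrt k,$$
where the $\mathcal N_k$ are independent standard complex Gaussians.

Let $m$ be the uniform probability measure on $\mathbb T$. Fix $0<\gamma\le\gamma_c:=\sqrt{2\beta}$. For $L\ge2$, set $s_L=1$ if $\gamma<\gamma_c$, and $s_L=\sqrt{\log L}$ if $\gamma=\gamma_c$. Define
$$d\nu_L(z)=s_L\,\frac{|P_\infty(e^{-1/L}z)|^\gamma}{\mathbb E|P_\infty(e^{-1/L})|^\gamma}\,dm(z).$$

**(B) Gaussian multiplicative chaos.** As $L\to\infty$, $\nu_L$ converges weakly in probability to a finite random measure $\mu$, which almost surely has no atoms [B, DRSV, JS]. Its mass $M=\mu(\mathbb T)$ has the law of
$$\frac{\mathcal E^{-\gamma^2/(2\beta)}}{\Gamma(1-\gamma^2/(2\beta))}\quad(\gamma<\gamma_c),\qquad \frac1{\sqrt\pi\,\mathcal E}\quad(\gamma=\gamma_c),$$
where $\mathcal E$ is a standard exponential variable ([R]; for the critical constant see [AN, Theorem 1]). Finally,
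$$\sup_{L\ge2}\mathbb E\,\nu_L(\mathbb T)^q<\infty\qquad(0<q<1).$$

The last bound is trivial for $\gamma<\gamma_c$. For $\gamma=\gamma_c$ it follows by conditional Jensen from [SZ, Proposition 3.2], which gives
$$\mathbb E\Big(\int\Big|\exp\sum_{k\le L}\mathcal N_kz^k/\sqrt k\Big|^2dm\Big)^q\le C_q\big(L/\sqrt{\log L}\big)^q.$$

### 1.4 General results

**Theorem 2.** *Let $\beta\ge2$ and $\gamma=2$, and write $\hat\mu(d)=\int\bar z^d\,d\mu$. Let $Z$ be standard complex Gaussian, $\xi_1,\xi_2$ standard real Gaussian, and $\phi$ a uniform angle, all independent of each other and of $\mu$. Let $n\to\infty$ with $N\ge2n$. Then, jointly with $\mu$, the variable $\sqrt{s_n}\,c_n^{(N)}/\sigma_{N,n}$ converges in law to*
$$\sqrt M\,Z\qquad\text{if }N-2n\to\infty,$$
*and to*
$$e^{\mathrm i\phi}\Big(\sqrt{\tfrac{M+|\hat\mu(d)|}2}\;\xi_1+\mathrm i\sqrt{\tfrac{M-|\hat\mu(d)|}2}\;\xi_2\Big)\qquad\text{if }N-2n=d\text{ is fixed}.$$
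*All absolute moments of order in $(0,2)$ converge.*

Theorem 1 is the case $\beta=2$, in which $\gamma=\gamma_c$. Indeed, $Z/\sqrt{\mathcal E}$ and $\xi_1/\sqrt{\mathcal E}$ have the stated densities, and $\mathbb E|Z/\sqrt{\mathcal E}|^{2q}=\Gamma(1+q)\Gamma(1-q)$. We do not treat the coefficients for $\beta<2$, where the exponent $2$ is supercritical.

**Theorem 3.** *For every $\beta>0$,*
$$\sqrt{\log N}\,\frac{|\chi_N|^{\sqrt{2\beta}}}{\mathbb E|\chi_N(1)|^{\sqrt{2\beta}}}\,dm\longrightarrow\mu$$
*weakly in probability, where $\mu$ is the critical chaos. For $0<q<1$, the $q$-th moment of the total mass converges to $\pi^{-q/2}\Gamma(1-q)$. In particular, for $\beta=2$,*
$$\frac{\sqrt{\pi\log N}}{N}\int|\chi_N|^2\,dm\longrightarrow\frac1{\mathcal E}\quad\text{in law}.$$

This is the freezing point in the predictions of Fyodorov and Keating [FK]; see also [KW]. Subcritical convergence is due to [W, NSW] for $\beta=2$, and to Lambert and Najnudel [LN] for all $\beta$. At criticality, Lambert, Najnudel, Paquette and Zeitouni [LNPZ] recently identified the limit of the derivative martingale of the polynomials $P_{2^j}$ as a multiple of $\mu$. Theorem 3 concerns the critical power of $\chi_N$ itself, with deterministic normalization, and its proof does not use [LNPZ]. An analogue for complex i.i.d. matrices is the subject of [CFG].

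**Method.** Following [CN, LN], we compare $P_k$ on the circle with $P_\infty$ inside the disc. Critical chaos is not uniformly integrable, which usually forces barrier estimates. We avoid them by conditioning on $\alpha_1,\dots,\alpha_k$, with $k$ a small fixed fraction of $L$. The limit $\mu$ is then almost determined, while the *conditional* second moment of $\nu_L(\mathbb T)$ is tight.

A conditional law of large numbers then shows how $\|P_k\|_2^2$ is shared among the coefficients. This identifies the bracket in a martingale central limit theorem. The combination of that theorem with Parseval's identity and a Tauberian argument comes from [NPS, NPSV, AN]. Here it is applied in the filtration of the $\alpha_j$ rather than that of the $\mathcal N_j$.

## 2. Conditional estimates

Let $\mathcal F_k=\sigma(\eta,\alpha_1,\dots,\alpha_k)$ and $\mathbb E_k=\mathbb E(\cdot\mid\mathcal F_k)$. Constants may depend on $\beta$ and $\gamma$. Parameters may depend on a suppressed index tending to infinity, and we pass to subsequences freely.

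The polynomial $P_k$ has no zeros in the closed disc, and $|P_k^*|\le|P_k|$ there, with equality on $\mathbb T$ [S, §1.7]. For $0<r\le1$ and $z\in\mathbb T$,
$$r^{\gamma k}|P_k(z)|^\gamma\le|P_k(rz)|^\gamma\le(\mathsf P_r*|P_k|^\gamma)(z),\tag2$$
where $\mathsf P_r$ is the Poisson kernel (a point mass if $r=1$). The first inequality follows from $|1-rw|\ge r|1-w|$ for $|w|\le1$. The second is subharmonicity.

Put $X_j(z)=(P_j(z),z^{-j}P_j^*(z))^{\top}$. By (1), $X_\ell=T_{k,\ell}X_k$, where
$$T_{k,\ell}=(I-A_\ell)\cdots(I-A_{k+1}),\qquad A_j(z)=\begin{pmatrix}0&\alpha_jz^j\\ \bar\alpha_jz^{-j}&0\end{pmatrix}.$$
The matrix $T_{k,\ell}(z)$ is invertible and independent of $\mathcal F_k$, and its law depends only on $|z|$. Multiplying every $\alpha_j$ by $\omega\in\mathbb T$ shows that its first row $(U,V)$ has the same law as $(U,\omega V)$.

**Lemma 4.** *Let $p>0$, $K\ge1$ and $k\ge1$. Then $\mathbb E_k|P_\ell(z)|^p\le C_{p,K}|P_k(z)|^p$ in each of the following cases:*

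*(a) $k\le\ell\le Kk$ and $|z|\le1$;*

*(b) $k\le\ell\le\infty$ and $|z|\le e^{-1/(Kk)}$.*

*Proof.* We may assume $p\ge2$. Let $x_j=(\mathbb E_k|P_j(z)|^p)^{2/p}$, and define $y_j$ likewise from $P_j^*$. We use the two-point inequality
$$\tfrac12\big(|a+b|^p+|a-b|^p\big)\le\big(|a|^2+(p-1)|b|^2\big)^{p/2}.$$
Together with the symmetry of $\alpha_j$ and Minkowski's inequality, it gives
$$x_j\le x_{j-1}+\frac Cjy_{j-1},\qquad y_j\le|z|^2y_{j-1}+\frac Cjx_{j-1}.$$
Since $y_j\le x_j$, case (a) follows.

In case (b), let $D=C/(1-|z|^2)=O_p(Kk)$ and $u_j=x_j+Dy_j/(j+1)$. Then $u_j\le(1+CD/j^2)u_{j-1}$. Hence $x_\ell\le e^{CD/k}(1+D/k)x_k$. Fatou's lemma covers $\ell=\infty$. ∎

In particular, $P_\ell(z)\to P_\infty(z)$ in every $L^p$ when $|z|<1$. Write
$$\Lambda_\ell(r)=\mathbb E|P_\ell(r)|^\gamma,\qquad\Lambda_k=\Lambda_k(1),\qquad d\mu_k=\frac{s_k}{\Lambda_k}|P_k|^\gamma dm,\qquad M_k=\mu_k(\mathbb T).$$
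Averaging over the phase of $\alpha_\ell$ shows that $\Lambda_\ell(r)$ is nondecreasing in $\ell$. So by (2),
$$\Lambda_\ell(r)\ge r^{\gamma k}\Lambda_k\qquad(k\le\ell\le\infty).\tag3$$

**Lemma 5.** *There is a nondecreasing function $\varepsilon(t)$, tending to $0$ as $t\to0$, with the following property. Let $1\le k\le\ell\le\infty$ and $r=e^{-t/k}$, where $t\ge0$ is sufficiently small, and $t>0$ if $\ell=\infty$. Then*
$$\int\Big|\frac{\mathbb E_k|P_\ell(rz)|^\gamma}{\Lambda_\ell(r)}-\frac{|P_k(z)|^\gamma}{\Lambda_k}\Big|\,dm(z)\le\varepsilon(t)\int\frac{|P_k|^\gamma}{\Lambda_k}\,dm .$$

*Proof.* By $L^p$ convergence it suffices to treat finite $\ell$.

For a polynomial $Q$ of degree at most $k$, Bernstein's inequality $\|zQ'\|_\gamma\le k\|Q\|_\gamma$ holds for all $\gamma>0$ [Ar]. Apply it to the expansion $Q(rz)=\sum_{j\ge0}(-t/k)^j(z\partial_z)^jQ/j!$. For $t\le1$ this gives
$$\int|Q(rz)-Q(z)|^\gamma dm\le Ct^\gamma\int|Q|^\gamma dm.$$
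Taking $Q=P_k$ and $Q=P_k^*$, we obtain
$$\int|X_k(rz)-X_k(z)|^\gamma dm\le Ct^\gamma\int|P_k|^\gamma dm.\tag4$$

Let $(U,V)$ be the first row of $T_{k,\ell}(r)$. Put $\kappa=\mathbb E|U+V|^\gamma$ and $\Psi(x)=\kappa^{-1}\mathbb E|Ux_1+Vx_2|^\gamma$ for $x\in\mathbb C^2$. Then
$$\mathbb E_k|P_\ell(rz)|^\gamma=\kappa\,\Psi(X_k(rz)).$$
Phase invariance gives $\Psi(x)=|x_1|^\gamma$ whenever $|x_1|=|x_2|$. Together with subharmonicity, it also gives $\mathbb E|U|^\gamma\le\kappa$ and $\mathbb E|V|^\gamma\le\kappa$.

For each $\delta>0$ we have $\big||a+b|^\gamma-|a|^\gamma\big|\le\delta|a|^\gamma+C_\delta|b|^\gamma$. Hence
$$|\Psi(x+y)-\Psi(x)|\le\delta\Psi(x)+C_\delta|y|^\gamma,$$
uniformly in $k,\ell,r$. Take $x=X_k(z)$ and $x+y=X_k(rz)$, and use (4):
$$\int\big|\kappa^{-1}\mathbb E_k|P_\ell(rz)|^\gamma-|P_k(z)|^\gamma\big|\,dm\le(\delta+C_\delta t^\gamma)\int|P_k|^\gamma dm .$$
Taking expectations gives $|\Lambda_\ell(r)/\kappa-\Lambda_k|\le(\delta+C_\delta t^\gamma)\Lambda_k$. Since $\delta$ is arbitrary, these two inequalities prove the lemma. ∎

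## 3. Oscillating test functions

Since $\mu\otimes\mu$ gives no mass to the diagonal, we have the following fact.

**(D)** Let random positive measures $\rho_k$ converge to $\mu$ weakly in probability. Let deterministic kernels $\mathcal K_k(z,z')$ be uniformly bounded, and tend to zero uniformly on $\{|z-z'|\ge\epsilon\}$ for each $\epsilon>0$. Then $\iint\mathcal K_k\,d\rho_k\,d\rho_k\to0$ in probability.

A *test function* will mean one of two things:

- a fixed $f\in C(\mathbb T)$, in which case we put $\langle f\rangle=\mu(f)$;
- when $\gamma=2$, a sequence $f=\bar z^d$ with $|d|\to\infty$ at any rate, in which case we put $\langle f\rangle=0$.

**Lemma 6.** *For every test function, $\nu_L(f)\to\langle f\rangle$ in probability whenever $L\to\infty$.*

*Proof.* Only the second case needs proof. Write $F=P_\infty$, $r=e^{-1/L}$ and $w_L=\mathbb E|F(r)|^2/s_L$. Note that $w_{2L}\asymp w_L$.

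Fix a small $\delta>0$. Let $a$ be independent of $F$, with a smooth density supported in $\{|a|\le\delta\}$. Let $\varphi_a(z)=(z+a)/(1+\bar az)$. The covariance $-\log(1-z\bar w)$ of $G$ shows that $G\circ\varphi_a-G(a)$ has the law of $G$. Therefore $\nu_L(\bar z^d)$ has the law of $|F(a)|^{-2}Y$, where
$$Y=w_L^{-1}\int\bar z^d\,|F(\varphi_a(rz))|^2\,dm(z).$$

Substitute $\zeta=\varphi_a(z)$; the Jacobian is $1+O(\delta)$. The difference $\varphi_a(rz)-r\varphi_a(z)$ vanishes at $r=1$ and has $r$-derivative $O(\delta)$, so it is $O(\delta/L)$. Cauchy's formula on the circle of radius $\sqrt r$ gives
$$|F(\varphi_a(rz))-F(r\zeta)|\le\frac{C\delta}L\int\frac{|F(\sqrt r\,u)|}{|\sqrt r\,u-r\zeta|^2}\,dm(u).$$
The right side is a convolution with a kernel of $L^1$ norm $O(\delta)$. By Young's inequality and Cauchy–Schwarz,
$$Y=Y'+O\big(\delta\,\nu_{2L}(\mathbb T)\big),\qquad Y'=\int\varphi_{-a}(\zeta)^{-d}\,d\nu_L(\zeta).$$

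Now $\mathbb E(|Y'|^2\mid F)=\iint\mathcal K_d\,d\nu_L\,d\nu_L$, where
$$|\mathcal K_d(\zeta,\zeta')|=\Big|\mathbb E\exp\Big(2\mathrm i d\,\operatorname{Im}\log\frac{1-a\bar\zeta}{1-a\bar\zeta'}\Big)\Big|.$$
The logarithm is holomorphic in $a$, and its derivative has modulus at least $|\zeta-\zeta'|/4$. Integration by parts in $a$ gives $\mathcal K_d=O_{\delta,\epsilon}(1/|d|)$ on $\{|\zeta-\zeta'|\ge\epsilon\}$. By (D), $Y'\to0$ in probability.

Finally, $\nu_{2L}(\mathbb T)$ is tight and $\sup_{|a|\le1/2}|F(a)|^{-2}<\infty$. Letting $\delta\to0$ completes the proof. ∎

## 4. Convergence to chaos

**Proposition 7.** *For $0<q<1$ we have $\sup_{k\ge2}\mathbb E M_k^q<\infty$. For every test function, $\mu_k(f)\to\langle f\rangle$ in probability as $k\to\infty$.*

*Proof.* Fix a small $t>0$ and put $L=k/t$. Then $s_L/s_k\to1$. Lemma 5 gives
$$\Big|\frac{s_k}{s_L}\mathbb E_k\nu_L(f)-\mu_k(f)\Big|\le\varepsilon(t)\|f\|_\infty M_k.\tag5$$
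Minkowski's inequality, Lemma 4(b), (2) and (3) give
$$\big(\mathbb E_k\nu_L(\mathbb T)^2\big)^{1/2}\le\frac{C_ts_L}{\Lambda_\infty(e^{-1/L})}\int|P_k(e^{-1/L}z)|^\gamma dm\le C_t'M_k.\tag6$$

First choose $t$ with $\varepsilon(t)\le1/2$. By Hölder's inequality, (5) and (6),
$$\mathbb E_k\nu_L(\mathbb T)^q\ge\frac{(\mathbb E_k\nu_L(\mathbb T))^{2-q}}{(\mathbb E_k\nu_L(\mathbb T)^2)^{1-q}}\ge cM_k^q .$$
Taking expectations and using (B) proves the moment bound. In particular, $M_k$ is tight.

The variable $\langle f\rangle$ is $\mathcal F_\infty$-measurable. So there are $\mathcal F_k$-measurable variables $Y_k$ tending to $\langle f\rangle$ in probability. For fixed $t$, Lemma 6 shows that $\Delta=\nu_L(f)-Y_k$ tends to $0$ in probability. By (6), $\mathbb E_k|\Delta|^2$ is tight. For every $\delta>0$,
$$\mathbb E_k|\Delta|\le\delta+\big(\mathbb E_k|\Delta|^2\big)^{1/2}\,\mathbb P(|\Delta|>\delta\mid\mathcal F_k)^{1/2},$$
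and the last factor tends to zero in probability. Thus $\mathbb E_k\nu_L(f)\to\langle f\rangle$ in probability. Now use (5) and let $t\to0$. ∎

The next lemma is a conditional law of large numbers.

**Lemma 8.** *Fix $K$. Let $k\to\infty$, $k\le\ell\le Kk$ and $e^{-K/k}\le r\le1$. Let $f:\mathbb T\to\mathbb C$ and the row vector $h:\mathbb T\to\mathbb C^2$ be continuous, $\mathcal F_k$-measurable, and bounded by a fixed constant. Then*
$$Y=\frac{s_k}{\Lambda_k}\int f(z)\,|h(z)X_\ell(rz)|^\gamma\,dm(z)$$
*satisfies $Y-\mathbb E_kY\to0$ in probability.*

*Proof.* Write $T=T_{k,\ell}$. Since $r^{\pm j}\le e^{K^2}$ for $j\le\ell$, the two-point argument of Lemma 4 applies to the columns of $T(rz)$. It shows that each moment of $\|T(rz)\|$ is bounded.

We claim that if $|z-z'|\ge\epsilon$, with $z,z'\in\mathbb T$ allowed to vary, then every limit law of $(T(rz),T(rz'))$ is a product measure.

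Split $(k,\ell]$ into a fixed number $H$ of intervals $J$ of length $O(k/H)$. Let $S_J=\sum_{j\in J}A_j$, and let $\tilde T$ be the ordered product of the matrices $I-S_J$. Then $T-\tilde T$ is the sum of those products $\pm A_{j_1}\cdots A_{j_u}$, with $j_1>\dots>j_u$, in which two indices lie in the same interval. Distinct products are orthogonal in $L^2$. There are $O(k^2/H)$ pairs of indices lying in a common interval, so
$$\mathbb E\|T(rz)-\tilde T(rz)\|^2\le C\,\frac{k^2}H\cdot\frac1{k^2}\Big(1+\frac Ck\Big)^{Kk}\le \frac{C_K}H .$$

The entries of the $S_J(rz)$ and $S_J(rz')$ are sums of $O(k)$ independent centered terms with fourth moments $O(k^{-2})$. Hence all their joint limit laws are Gaussian. Each covariance between a real coordinate at $z$ and one at $z'$ is a linear combination of the sums
$$\sum_{j\in J}v_jr^{2ej}(z\bar z')^{\pm j},\qquad e\in\{-1,0,1\}.$$
These are $O_K(1/(k\epsilon))$ by summation by parts. So $\tilde T(rz)$ and $\tilde T(rz')$ are asymptotically independent. Letting $H\to\infty$ proves the claim.

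Now define
$$\mathcal K_k(z,z')=\sup\big|\operatorname{Cov}\big(|yT(rz)x|^\gamma,\ |y'T(rz')x'|^\gamma\big)\big|,$$
where the supremum is over unit rows $y,y'$ and unit columns $x,x'$. By the claim, the moment bounds and compactness of the unit sphere, $\mathcal K_k$ satisfies the hypothesis of (D).

Since $|X_k(rz)|\le C_K|P_k(rz)|$, inequality (2) gives
$$\mathbb E_k|Y-\mathbb E_kY|^2\le C\iint\mathcal K_k\,d\rho_k\,d\rho_k,\qquad\rho_k=\mathsf P_r*\mu_k.$$
Since $r\to1$, Proposition 7 gives $\rho_k\to\mu$. Apply (D) and the conditional Chebyshev inequality. ∎

**Corollary 9.** *Fix $t\ge0$. Let $\ell\to\infty$ and $r=e^{-t/\ell}$. For every test function,*
$$\frac{s_\ell}{\Lambda_\ell(r)}\int f(z)|P_\ell(rz)|^\gamma dm(z)\to\langle f\rangle\quad\text{in probability}.$$

*Proof.* Take $k=\lfloor\epsilon\ell\rfloor$. By Lemma 8 and (3), we may replace the left side by its conditional expectation given $\mathcal F_k$. By Lemma 5, this differs from $\mu_k(f)$ by at most $(\varepsilon(\epsilon t)+o(1))\|f\|_\infty M_k$. Apply Proposition 7 and let $\epsilon\to0$. ∎

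**Proof of Theorem 3.** Take $\gamma=\gamma_c$, $\ell=N-1$ and $k=\lfloor\epsilon N\rfloor$. On $\mathbb T$, the function $B_j=zP_{j-1}^*/P_{j-1}$ has modulus one, and
$$|\chi_N|^\gamma=|P_\ell|^\gamma g(\eta B_N),\qquad g(u)=|1-u|^\gamma .$$
Hence $\mathbb E|\chi_N(1)|^\gamma=\Lambda_\ell\int g\,dm$.

As in [LN], we treat the Fourier modes of $g$ separately. By (1),
$$P_j=P_{j-1}(1-\alpha_jB_j),\qquad B_{j+1}=zB_j\,\frac{1-\overline{\alpha_jB_j}}{1-\alpha_jB_j}.$$
Given $\mathcal F_{j-1}$, the variable $\alpha_jB_j$ has the law of $\alpha_j$. So for fixed $d\in\mathbb Z$,
$$\big|\mathbb E_k\big[|P_\ell|^\gamma(\eta B_N)^d\big]\big|=|P_k|^\gamma\prod_{j=k+1}^\ell|e_j(d)|,$$
where, by Taylor expansion,
$$e_j(d)=\mathbb E\big[(1-\alpha_j)^{\gamma/2-d}(1-\bar\alpha_j)^{\gamma/2+d}\big]=1+(\gamma^2/4-d^2)v_j+O_d(j^{-3/2}).$$
For $d=0$ the product equals $\Lambda_\ell/\Lambda_k$. For $d\ne0$, its ratio to $\Lambda_\ell/\Lambda_k$ tends to $\epsilon^{\vartheta d^2}$.

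Approximating $g$ uniformly by trigonometric polynomials, we obtain
$$\frac{\mathbb E_k|\chi_N(z)|^\gamma}{\mathbb E|\chi_N(1)|^\gamma}=(1+\Delta(z))\frac{|P_k(z)|^\gamma}{\Lambda_k}.$$
Here $\|\Delta\|_\infty$ has a deterministic bound that tends to zero when $N\to\infty$ and then $\epsilon\to0$.

Since $\chi_N=(1,-\eta z^N)X_\ell$, Lemma 8 and Proposition 7 now give the weak convergence.

Averaging the total mass over $\eta$ alone gives $(s_N/s_{N-1})M_{N-1}$. By Jensen's inequality and Proposition 7, its moments of every order $q<1$ are bounded. They therefore converge. ∎

## 5. Second-order structure of the coefficients

From now on $\gamma=2$ and $\vartheta\le1$. Write $P_j=\sum_na_{j,n}z^n$, with $a_{j,n}=0$ unless $0\le n\le j$. By (1) and (A),
$$a_{j,n}=a_{j-1,n}-\alpha_j\overline{a_{j-1,j-n}},\qquad c_n^{(N)}=a_{N-1,n}-\eta\,\overline{a_{N-1,N-n}}.\tag7$$
Thus $a_{j,n}$ is a martingale in $j$.

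The variances $b_{j,n}=\mathbb E|a_{j,n}|^2$ satisfy $b_{j,n}=b_{j-1,n}+v_jb_{j-1,j-n}$. Induction on $N$ gives
$$b_{N-1,n}=(1-n/N)\,\sigma_{N,n}^2\qquad(0\le n\le N).\tag8$$
By Stirling's formula, $\sigma^2_{N,n}\asymp((n+1)(N-n+1)/N)^{\vartheta-1}$, and
$$\sigma_{N,n}^2\sim\frac{(n(1-n/N))^{\vartheta-1}}{\Gamma(\vartheta)}\qquad\text{when }n\to\infty\text{ and }N-n\to\infty.\tag9$$
In particular, $b_{\ell,i}\le C(i+1)^{\vartheta-1}$. For any interval of integers $I$,
$$\Lambda_\ell=\sum_ib_{\ell,i}\asymp\ell^\vartheta,\qquad\sum_{i\in I}b_{\ell,i}\le C|I|^\vartheta.\tag{10}$$

**Lemma 10.** *Let $\ell\to\infty$, and let $d$ be constant or satisfy $|d|\to\infty$. For any sequence of intervals $I$,*
$$\frac{s_\ell}{\Lambda_\ell}\sum_{i\in I}a_{\ell,i+d}\overline{a_{\ell,i}}-\frac{\langle\bar z^d\rangle}{\Lambda_\ell}\sum_{i\in I}b_{\ell,i}\to0\quad\text{in probability}.$$

*Proof.* We may assume $|d|\le\ell$ and $I\subset[0,\ell]$. Let $D(g)$ be the displayed difference with the indicator of $I$ replaced by the weight $g(i/\ell)$. With $r=e^{-t/\ell}$, Parseval's identity gives
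$$\int\bar z^d|P_\ell(rz)|^2dm=r^d\sum_ia_{\ell,i+d}\overline{a_{\ell,i}}\,r^{2i},\qquad\Lambda_\ell(r)=\sum_ib_{\ell,i}r^{2i}.$$
The factor $r^{-d}$ is bounded, and it tends to $1$ if $d$ is constant. So Corollary 9 gives $D(g)\to0$ for $g(x)=e^{-2tx}$, $t\ge0$.

These functions span a dense subspace of $C[0,1]$, and $|D(g)|\le\|g\|_\infty(M_\ell+M)$. Hence $D(g)\to0$ for all continuous $g$.

Pass to a subsequence along which the endpoints of $I/\ell$ converge. For each $\epsilon>0$, there is a fixed continuous $g$ with values in $[0,1]$ such that $g(i/\ell)=\mathbf 1_I(i)$ outside a set $S$. Here $S$ consists of the $i$ for which $i/\ell$ is within $\epsilon$ of a limiting endpoint.

Apply the continuous case, with $d=0$, to a majorant of $\mathbf 1_S$. By (10),
$$\frac{s_\ell}{\Lambda_\ell}\sum_{i\in S}|a_{\ell,i}|^2\le C\epsilon^\vartheta M+o_{\mathbb P}(1).$$
By Cauchy–Schwarz and the tightness of $M_\ell$, the contribution of $S$ is negligible as $\epsilon\to0$. ∎

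**Lemma 11.** *(a) If $1\le k<n$ and $k\le\ell\le Kk$, then $\mathbb E_k|a_{\ell,n}|^2\le C_K\|P_k\|_2^2/k$.*

*(b) If $n\ge2$, $k=\lfloor n/2\rfloor$ and $3n\le\ell<N$, then $\mathbb E_k|c_n^{(N)}-a_{\ell,n}|^2\le C\|P_k\|_2^2/\ell$.*

*Proof.* By the martingale property, $\mathbb E_k|a_{j,i}|^2$ is nondecreasing in $j\ge k$. In (a) we have $a_{k,n}=0$, so
$$\mathbb E_k|a_{\ell,n}|^2=\sum_{j=k+1}^\ell v_j\,\mathbb E_k|a_{j-1,j-n}|^2\le v_k\,\mathbb E_k\|P_\ell\|_2^2 .$$
Now use Lemma 4(a).

For (b), let $j\ge3n$. The same identity, followed by Lemma 4(b), gives
$$\mathbb E_k|a_{j-1,j-n}|^2=\sum_{i=j-n}^{j-1}v_i\,\mathbb E_k|a_{i-1,i-j+n}|^2\le\frac Cj\sum_{u<n}\mathbb E_k|a_{j,u}|^2\le\frac Cj\,\mathbb E_k\|P_j(e^{-1/n}\cdot)\|_2^2\le\frac Cj\|P_k\|_2^2 .$$
By (7),
$$c_n^{(N)}-a_{\ell,n}=-\sum_{\ell<j<N}\alpha_j\overline{a_{j-1,j-n}}-\eta\,\overline{a_{N-1,N-n}}.$$
Its conditional second moment is therefore at most $C\|P_k\|_2^2\big(\sum_{j>\ell}j^{-2}+N^{-1}\big)$. ∎

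## 6. The central limit theorem

We use the stable martingale central limit theorem [HH, Corollary 3.1] in the following form. Consider real, centered, square-integrable martingales in one fixed filtration $(\mathcal F_j)$. Suppose that their terminal predictable brackets converge in probability to a finite variable $\Sigma$. Suppose also that the sums of the conditional fourth moments of their increments tend to zero in probability. Then their terminal values converge stably to a variable that, given $\mathcal F_\infty$, is centered Gaussian with variance $\Sigma$. Stable convergence means convergence in law jointly with every $\mathcal F_\infty$-measurable variable.

**Proposition 12.** *Fix $R$ and $\epsilon>0$. Let $\ell\to\infty$ and $n_1,\dots,n_R\in[\epsilon\ell,(1-\epsilon)\ell]$. Suppose that each difference $n_u-n_w$ is constant or tends to $\pm\infty$. Then*
$$\Big(\sqrt{s_\ell/b_{\ell,n_u}}\;a_{\ell,n_u}\Big)_{u\le R}$$
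*converges stably to a vector $W$. Given $\mathcal F_\infty$, this vector is centered complex Gaussian, with*
$$\mathbb E(W_uW_w\mid\mathcal F_\infty)=0,\qquad\mathbb E(W_u\overline{W_w}\mid\mathcal F_\infty)=\langle\bar z^{\,n_u-n_w}\rangle .$$

*Proof.* Constants may depend on $\epsilon$. Put $k=\lfloor\epsilon\ell/2\rfloor$ and $\tau=\Lambda_\ell/(\ell s_\ell)$. By (8)–(10),
$$b_{\ell,n_u}/s_\ell\asymp\tau,\qquad \|P_k\|_2^2/k\asymp\tau M_k.$$
The martingales $a_{j,n_u}$ vanish for $j\le k$. Since $\mathbb E\alpha_j^2=0$, their unconjugated brackets are zero. Their Hermitian brackets are
$$V_{uw}=\sum_{j=k+1}^\ell\overline{y_{j,u}}\,y_{j,w},\qquad y_{j,u}=\sqrt{v_j}\,a_{j-1,j-n_u}.$$
We have $\mathbb EV_{uu}=b_{\ell,n_u}$. By Lemma 11(a), $\mathbb E_kV_{uu}\le C\tau M_k$.

*Step 1: freezing the time on blocks.* Fix $0<\delta<1$. Split $(k,\ell]$ into $O(1/\delta)$ blocks $J=(j',j'']$ of length at most $\delta k$. For $j\in J$, put
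$$\tilde y_{j,u}=\sqrt{v_{j'}}\,a_{j',j-n_u},$$
and define $\tilde V_{uw}$ from these. By (7),
$$\mathbb E_k|a_{j-1,j-n_u}-a_{j',j-n_u}|^2=\sum_{j'<i<j}v_i\,\mathbb E_k|a_{i-1,n_u-(j-i)}|^2\le C\delta\tau M_k.$$
Here Lemma 11(a) applies because $n_u-(j-i)>k$. Also $v_{j'}/v_j=1+O(\delta)$ and $\sum_{k<j\le\ell}v_j\le C$. Using Cauchy–Schwarz for the second bound, we get
$$\mathbb E_k\sum_j|y_{j,u}-\tilde y_{j,u}|^2\le C\delta\tau M_k,\qquad\mathbb E_k|V_{uw}-\tilde V_{uw}|\le C\sqrt\delta\,\tau M_k.\tag{11}$$
Since $\mathbb EM_k=s_k$, taking expectations also gives $\mathbb E\tilde V_{uu}=(1+O(\sqrt\delta))\,b_{\ell,n_u}$.

*Step 2: the brackets.* Apply Lemma 10 on each block, at time $j'$, with $I=J-n_u$ and $d=n_u-n_w$. Since $s_{j'}/s_\ell\to1$, summing over the blocks gives
$$\tilde V_{uw}=\langle\bar z^{\,n_u-n_w}\rangle\,\frac{\mathbb E\tilde V_{uu}}{s_\ell}+o_{\mathbb P}(\tau).$$
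By (11) and the tightness of $M_k$, we may let $\delta\to0$. This yields
$$V_{uw}=\langle\bar z^{\,n_u-n_w}\rangle\,\frac{b_{\ell,n_u}}{s_\ell}+o_{\mathbb P}(\tau).$$
The ratio $b_{\ell,n_u}/b_{\ell,n_w}$ is bounded, and it tends to $1$ when $n_u-n_w$ is constant. So the normalized brackets converge to the stated covariances.

*Step 3: negligible increments.* We have
$$\max_j|y_{j,u}|^2\le2\sum_j|y_{j,u}-\tilde y_{j,u}|^2+2\max_J\sum_{j\in J}|\tilde y_{j,u}|^2 .$$
The first term is controlled by (11). By Lemma 10 and (10), the second is at most $C\delta^\vartheta M\tau+o_{\mathbb P}(\tau)$. Letting $\delta\to0$ gives $\max_j|y_{j,u}|^2=o_{\mathbb P}(\tau)$.

Since $\mathbb E|\alpha_j|^4\le Cv_j^2$, the conditional fourth moments of the increments sum to at most
$$CV_{uu}\max_j|y_{j,u}|^2=o_{\mathbb P}(\tau^2).$$
Apply the martingale central limit theorem to the real part of each complex linear combination of the normalized martingales. The Cramér–Wold device completes the proof. ∎

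**Proof of Theorem 2.** Passing to a subsequence, assume that $n/N\to x\in[0,1/2]$.

*The case $x>0$.* Apply Proposition 12 with $\ell=N-1$, $n_1=n$ and $n_2=N-n$. By (7), (8) and stability,
$$\frac{\sqrt{s_n}\,c_n^{(N)}}{\sigma_{N,n}}\longrightarrow Y:=\sqrt{1-x}\;W_1-\eta\sqrt x\;\overline{W_2}.$$
The $\sigma$-field $\mathcal F_\infty$ contains $\eta$. Given it, $Y$ is centered Gaussian, with
$$\mathbb E(|Y|^2\mid\mathcal F_\infty)=M,\qquad\mathbb E(Y^2\mid\mathcal F_\infty)=-2\eta\sqrt{x(1-x)}\,\langle\bar z^{\,2n-N}\rangle .$$

If $N-2n\to\infty$, the second quantity is zero, so $Y$ is distributed as $\sqrt M Z$.

If $N-2n=d$, then $x=1/2$ and the second quantity is $-\eta\overline{\hat\mu(d)}$. Given $\mu$, this is uniform on the circle of radius $|\hat\mu(d)|$. For the variable in the theorem, the corresponding two moments given $(\mu,\phi)$ are $M$ and $e^{2\mathrm i\phi}|\hat\mu(d)|$. So the two laws agree.

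*The case $x=0$.* Fix an integer $K\ge3$. By (8) and (9), $b_{Kn,n}/\sigma_{N,n}^2\to(1-1/K)^\vartheta$. Proposition 12 then gives
$$\sqrt{s_n}\,a_{Kn,n}/\sigma_{N,n}\longrightarrow(1-1/K)^{\vartheta/2}\sqrt M\,Z\quad\text{stably}.$$
With $k=\lfloor n/2\rfloor$, Lemma 11(b) gives
$$\frac{s_n}{\sigma_{N,n}^2}\,\mathbb E_k|c_n^{(N)}-a_{Kn,n}|^2\le\frac{CM_k}K .$$
Since $M_k$ is tight, letting $K\to\infty$ gives the limit $\sqrt MZ$.

*Moments.* Again let $k=\lfloor n/2\rfloor$. If $2n\le N\le3n$, apply Lemma 11(a) to both terms of $c_n^{(N)}$ in (7). If $N>3n$, apply both parts of Lemma 11 with $\ell=3n$. In either case,
$$\frac{s_n}{\sigma_{N,n}^2}\,\mathbb E_k|c_n^{(N)}|^2\le CM_k .$$
By conditional Jensen and Proposition 7, the normalized coefficients have bounded moments of order $2q$ for every $q<1$. This gives uniform integrability at every order below $2$, so those moments converge. ∎
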